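\documentclass{amsart}
\usepackage{amssymb,mathtools,enumerate,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb A}
\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
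\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fT}{\mathfrak T}
\newcommand{\Mor}{\mathfrak M^{\mathrm{or}}}
\newcommand{\sst}{\mathrm{ss}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Moduli of splittings and stable maps to Artin stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cX$ be a quotient stack in characteristic zero with a projective good moduli space. We compactify the stack of semistable maps from smooth curves to $\cX$ using maps from twisted nodal curves, and show that the compactification has a projective good moduli space. Stabilizers of any dimension are allowed. The proof constructs projective moduli of splittings of a good moduli space over a family of nodal curves.
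\end{abstract}

\maketitle

\section{Introduction}

Maps from smooth curves to a projective variety are compactified by Kontsevich's stable maps \cite{FP}. For Deligne--Mumford targets one uses the twisted stable maps of Abramovich and Vistoli \cite{AV}. When the target has positive dimensional stabilizers, two new problems arise: the twisting at the nodes is unbounded, and there are many ways to insert rational curves in a limit. Halpern-Leistner, Fernandez Herrero, Inchiostro and Stephens describe the extension of stable maps to stacks as an organizing question of the subject, and announce a proper moduli space for the target $B\SL_N$ \cite{HLHIS}. In this paper we construct a projective moduli space of stable maps for every quotient stack $\cX$ with a projective good moduli space $Y$ (Theorem \ref{thm:maps}).

A map from a curve to $\cX$ consists of a map to $Y$ together with a splitting of $\cX\to Y$ over it. Bejleri, Elmanto and Satriano proved that splittings exist after an alteration \cite{BES}, and Bejleri, Inchiostro and Satriano proved that a root stack suffices over a discrete valuation ring \cite{BIS}. We deduce Theorem \ref{thm:maps} from the fact that, over a family of nodal curves, splittings have projective moduli (Theorem \ref{thm:split}).

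We work over an algebraically closed field $k$ of characteristic $0$. Twisted curves are balanced and have stack structure only at the nodes. A \emph{good moduli space morphism} is a cohomologically affine morphism $\pi$ with $\pi_*\cO=\cO$. We use the basic properties of such morphisms \cite[\S4, Theorem 6.6]{Alper} without comment.

\subsection{Moduli of splittings over families of curves}

Let $B$ be a separated Deligne--Mumford stack of finite type over $k$, and let $C\to B$ be a family of connected proper nodal curves with a relatively ample line bundle. Let $\pi\colon\cX\to C$ be a good moduli space morphism of finite type with affine diagonal. A \emph{faithful $\SL_r$-bundle} is a rank $r$ vector bundle $\cE$ on $\cX$ with trivialized determinant such that $\cX\to C\times B\SL_r$ is representable. We fix one.

\begin{definition}
An \emph{orientation} of a twisted curve is a choice of one branch at each node. In a family, it is a section of the double cover of the singular locus formed by the branches. An \emph{expansion} of a family of nodal curves $C_T\to T$ is a morphism $\rho\colon\cC\to C_T$ from an oriented twisted curve over $T$ with the following property. On geometric fibers, $\rho$ is an isomorphism over the smooth locus, and the preimage of a node is either a node or a chain of rational curves joining the two branches. A \emph{twisted splitting} over a $B$-scheme $T$ is an expansion together with a lift $s\colon\cC\to\cX$ of $\cC\to C$.
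\end{definition}

\begin{definition}\label{def:ss}
Let $s$ be a map from a smooth projective curve to $\cX$, and let $\eta$ be the generic point of the curve. A \emph{degeneration} of $s$ is a map $[\bA^1/\bG_m]_{\kappa(\eta)}\to\cX$ whose value at $1$ is identified with $s(\eta)$. By the Rees construction it induces a decreasing filtration of the generic fiber of $F=s^*\cE$, and hence a filtration $F^\bullet$ by subbundles. Its \emph{weight} is $w=\sum_i i\deg\gr^iF$. We say $s$ is \emph{semistable} if $w\le0$ for every degeneration.
\end{definition}

For maps to $B\SL_r$ this is slope semistability. Suppose instead that $s(\eta)$ is \emph{properly stable}, meaning that it has finite stabilizer and is the only point in its fiber of $\pi$. Then all degenerations are trivial, so $s$ is semistable for every choice of $\cE$.

\begin{theorem}\label{thm:split}
The stack of twisted splittings of $\pi$ has an open substack $\cK$ of finite type over $B$ such that
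\begin{enumerate}[(i)]
\item there is a good moduli space morphism $\cK\to K$ with $K\to B$ representable and projective, and
\item over a geometric point of $B$ where the curve is smooth, the points of $\cK$ are exactly the semistable sections of $\pi$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}[(i)]
\item No smoothness or flatness is required of $\cX$.
\item The chains occurring in $\cK$ are explicit. They are indexed by simplices of a periodic triangulation of $\bR^r$ (Definition \ref{def:standard}). All the maps $s$ in $\cK$ are representable over $C$.
\end{enumerate}
\end{remark}

\subsection{Stable maps to Artin stacks}

Now let $\cX$ be a global quotient stack of finite type over $k$ with affine diagonal, and let $\pi\colon\cX\to Y$ be a good moduli space. There is a vector bundle on $\cX$ on which all stabilizers act faithfully. Adding the inverse of its determinant gives a faithful $\SL_r$-bundle $\cE$, which we fix.

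Let $\Mor_{g,n}$ be the stack of oriented twisted curves of genus $g$ with $n$ marked points. It is \'etale over the smooth stack of twisted curves \cite{Olsson}. Let $\Mor_{g,n}(\cX)$ be the stack of maps from such curves to $\cX$. Given an ample line bundle $\cO_Y(1)$, we write $\Mor_{g,n}(\cX,\delta)$ for the locus where its pullback has degree $\delta$.

\begin{theorem}\label{thm:maps}
Assume that $Y$ is projective, and that $2g-2+n>0$ or $\delta>0$. Then there is an open substack of finite type
\[
\cK_{g,n}(\cX,\delta)\subset\Mor_{g,n}(\cX,\delta)
\]
with the following properties.
\begin{enumerate}[(i)]
\item It has a projective good moduli space $K_{g,n}(\cX,\delta)$, which maps to the coarse space $\overline M_{g,n}(Y,\delta)$ of stable maps to $Y$.
\item It contains a map from a smooth curve if and only if that map is semistable.
\item It contains every map from a smooth curve whose generic point goes to a properly stable point. The coarse moduli space of these maps is an open subscheme of $K_{g,n}(\cX,\delta)$.
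\end{enumerate}
\end{theorem}

The theorem applies in particular to the stack of semistable points for any linearized action of a reductive group on a polarized projective scheme. It also applies to K-moduli.

\begin{corollary}\label{cor:fano}
Fix the dimension and volume of the fibers, and fix $g,n,\delta$ as above. Among the families of K-semistable Fano varieties of CM degree $\delta$ over oriented twisted $n$-pointed curves of genus $g$, there is an open substack of finite type with a projective good moduli space. It contains every family over a smooth curve with K-stable general fiber.
\end{corollary}

For quotients of affine schemes we obtain a moduli space for every value of the usual stability parameter, including values on a wall.

\begin{corollary}\label{cor:affine}
Let $\cX=[X/G]$ with $X$ affine of finite type and $G$ reductive, and let $2g-2+n>0$. Let $\cL$ be a line bundle on $\cX$, choose $\cE$ with $\cL\oplus\cL^{-1}$ as a summand, and let $\epsilon\in\bQ$. Then $\Mor_{g,n}(\cX)$ has an open substack of finite type whose good moduli space is projective over $X/\!\!/G$. It contains a map from a smooth curve if and only if $w+\epsilon\wt(\cL)\le0$ for every degeneration. Here $\wt(\cL)$ is the index at which the induced filtration of $s^*\cL$ jumps.
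\end{corollary}

\begin{remark}
The closest earlier results are the following.
\begin{enumerate}[(i)]
\item For vector bundles, compactification by chains of rational curves goes back to Gieseker \cite{Gieseker,NS,Kausz,SchmittH}; see \cite{FTT} for the target $B\bG_m$. Martens and Thaddeus compactified reductive groups by bundle chains indexed by a fan \cite{MT}. Solis used twisted chains to obtain a complete degeneration of the stack of $G$-bundles \cite{Solis}. Section \ref{sec:chains} builds on these ideas.
\item Halpern-Leistner and Fernandez Herrero constructed moduli of maps from a fixed smooth curve to a quotient stack \cite{HLH}. Definition \ref{def:ss} is a stability condition of the kind they study.
\item Quasimaps \cite{CKM} require a Deligne--Mumford semistable locus in the target. Di Lorenzo and Inchiostro \cite{DLI} treat quotient stacks with a dense properly stable locus by enlarging the target, so their boundary points are quasimaps to a different stack. Theorem \ref{thm:maps} keeps the target and needs no properly stable point.
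\item The proposal to equip the source curves with extra structure is due to \cite{HLHIS}, who use a line bundle with a cosection. Our extra structure is discrete, so it does not change the deformation theory.
\end{enumerate}
\end{remark}

\begin{remark}
If $\cX$ is smooth, then $\cK_{g,n}(\cX,\delta)$ inherits from the mapping stack the relative obstruction theory $R\Gamma(\cC,s^*\mathbb T_\cX)$, which lies in degrees $[-1,1]$. The construction depends on $\cE$ and on auxiliary choices, principally the triangulation. We do not study this dependence, twisted markings, gluing axioms, or the $\Theta$-stratification also asked for in \cite{HLHIS}.
\end{remark}

\section{Preliminary constructions for bundles on twisted chains}\label{sec:chains}

A map to $\cX$ is a vector bundle $\cV$ together with a section of an associated bundle $W(\cV)$ satisfying some equations. We will choose a bounded class of bundles on chains for which $W(\cV)$ pushes forward to a flat family of pure sheaves. For such bundles, a section cannot acquire poles along the chain alone. For line bundles on untwisted chains this mechanism appears in \cite{EP}.

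\subsection{Local models}

Fix positive integers $e_0,\dots,e_h$. Over $\bA^{h+1}=\Spec k[u_0,\dots,u_h]$ put $t=\prod u_i^{e_i}$ and $N=\{xy=t\}$. Let $\rho\colon\cN\to N$ be the toric stack with charts $[\{x_iy_i=u_i\}/\boldsymbol\mu_{e_i}]$, where the action has weights $(1,-1)$ and
\[
x=x_i^{e_i}\prod_{j<i}u_j^{e_j},\qquad y=y_i^{e_i}\prod_{j>i}u_j^{e_j}.
\]
Consecutive charts are glued by $y_i^{e_i}x_{i+1}^{e_{i+1}}=1$. The fiber over $u=0$ has $h+1$ nodes, of orders $e_0,\dots,e_h$.

We use the standard deformation theory of twisted chains \cite{Olsson,ACFW}. An expansion satisfies $R\rho_*\cO=\cO$, and a deformation of $\cC$ induces a unique deformation of $\cC\to C$. So the stack of expansions, with $C$ varying, is \'etale over the stack of oriented twisted curves. It is therefore smooth, and the singular curves form a normal crossings divisor. Moreover, $\cN\to N$ is versal. That is, near a node of $C$, an identification of a fiber of an expansion with the fiber of $\cN\to N$ over $u=0$ extends, \'etale locally on $C$, to an identification of the family with a pullback of $\cN\to N$.

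For $c=(c_0,\dots,c_h)$ with $e_ic_i\in\bZ$, let $\cO(c)$ be the invertible fractional ideal on $\cN$ generated on the $i$-th chart by $x_i^{e_ic_i}\prod_{j<i}u_j^{e_jc_j}$. Adding $1$ to every $c_i$ multiplies this ideal by $x$. For square matrices $A,A'$ over the base with $AA'=A'A=t$, put
\[
M(A,A')=\coker\begin{pmatrix}y&-A\\-A'&x\end{pmatrix}.
\]
This is the cokernel of a matrix factorization of $xy-t$, so it is flat over the base with pure one-dimensional fibers.

\begin{lemma}\label{lem:push}
Suppose $0\le c_i\le1$ for all $i$, and put $t_c=\prod u_i^{e_ic_i}$. Then $R\rho_*\cO(c)=(x,t_c)\cong M(t_c,t/t_c)$. The isomorphism $R\rho_*\cO(c)\cong M(t_c,t/t_c)$ persists after any base change.
\end{lemma}

\begin{proof}
Let $O_0=\{x_0\ne0\}$ and $O_{h+1}=\{y_h\ne0\}$. For $1\le p\le h$ let $O_p$ be the overlap of charts $p-1$ and $p$. A Laurent monomial $x^m\prod u_j^{\alpha_j}$ is a section of $\cO(c)$ on $O_p$ if and only if
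\[
\alpha_j\ge e_j(c_j-m)\ \text{ for } j<p,\qquad \alpha_j\ge0\ \text{ for } j\ge p.
\]
It is a section on the $i$-th chart if and only if it is one on both $O_i$ and $O_{i+1}$. As $p$ increases, the conditions become weaker if $m\ge1$ and stronger if $m\le0$. So the set of $p$ for which they hold is a final or an initial segment of $\{0,\dots,h+1\}$.

Each point of $\cN$ lies in an interval of charts. Hence cohomology is computed by the two-term complex from the sections on the charts to the sections on $O_1,\dots,O_h$. By the previous paragraph its differential is surjective in each monomial degree. The kernel is spanned by the monomials satisfying the conditions for all $p$, and these span $(x,t_c)$. Base change follows because $\cN$, $N$ and $M(t_c,t/t_c)$ are flat over $\bA^{h+1}$.
\end{proof}

\subsection{Standard bundles}

Let $\varepsilon_1,\dots,\varepsilon_r$ be the coordinates on $\bR^r$, and view characters of the diagonal torus of $\GL_r$ as integral linear forms. Fix a finite set $\Xi$ of nonzero characters. We require it to be stable under signed permutations of the coordinates and to contain all $\varepsilon_j$ and all $\varepsilon_i-\varepsilon_j$ with $i\ne j$.

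The hyperplanes $\xi=m$, for $\xi\in\Xi$ and $m\in\bZ$, cut $\bR^r$ into rational polytopes, which we call cells. Let $\Sigma$ be the barycentric subdivision of this complex. A vertex $b$ of $\Sigma$ is the average of the vertices of a cell. The dimension of that cell is the \emph{level} of $b$. Let $e(b)$ be the order of $b$ in $\bQ^r/\bZ^r$. The group $\Gamma=\bZ^r\rtimes S_r$ and the map $-1$ preserve $\Sigma$, levels and orders. The vertices of a simplex have distinct levels.

A \emph{word} is a nonempty subsequence $\lambda=(\lambda_0,\dots,\lambda_h)$ of
\begin{equation}\label{eq:word}
(b_0^+,b_1^+,\dots,b_r^+,b_r^-,\dots,b_1^-,b_0^-),
\end{equation}
where $b_0,\dots,b_r$ are the vertices of a maximal simplex, $b_i$ has level $i$, and the signs are labels. The \emph{model} of $\lambda$ is $\cN\to N$ with $e_i=e(\lambda_i)$, together with the bundle
\[
\cV_\lambda=\bigoplus_{j=1}^r\cO\big(\varepsilon_j(\lambda_0),\dots,\varepsilon_j(\lambda_h)\big).
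\]
We orient the $i$-th node by the $y_i$-axis if $\lambda_i$ has label $+$, and by the $x_i$-axis otherwise.

The stabilizers of $\cN$ act faithfully on $\cV_\lambda$. Acting on $\lambda$ by $\Gamma$ does not change the model up to isomorphism. Interchanging $x$ and $y$ reverses the word and negates both its vertices and its labels, which gives another word. Where $u_i$ is invertible, the model is locally that of the word with $\lambda_i$ deleted.

\begin{definition}\label{def:standard}
A rank $r$ bundle on an expansion $\cC\to C$ is \emph{standard} if, on each geometric fiber and \'etale locally at each node of $C$, the oriented expansion with its bundle is isomorphic to the fiber over $u=0$ of the model of some word.
\end{definition}

\begin{lemma}\label{lem:standard}
\begin{enumerate}[(i)]
\item If a bundle on a family of expansions is standard on one geometric fiber, then the family is pulled back from a model, \'etale locally at each node of that fiber of $C$. In particular, being standard is an open condition.
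\item Let $\cV$ be standard, and let $W$ be a representation of $\GL_r$ with weights in $\Xi\cup\{0\}$. Then $R\rho_*W(\cV)$ is a flat family of pure sheaves, and its formation commutes with base change.
\end{enumerate}
\end{lemma}

\begin{proof}
The vertices of a word lie in one closed cell, on which each $\xi\in\Xi$ takes values in an interval $[m,m+1]$. The bundle $W(\cV_\lambda)$ is the sum of the $\cO(\xi(\lambda_0),\dots,\xi(\lambda_h))$ over the weights $\xi$ of $W$. So Lemma \ref{lem:push} proves (ii) for pullbacks of models.

For (i), use versality to identify the expansion with a pullback of $\cN\to N$. The given bundle $\cV$ is isomorphic to $\cV_\lambda$ on the fiber. Since $\Xi$ contains the roots, $R^1\rho_*$ of $\mathcal Hom(\cV_\lambda,\cV)$ vanishes on that fiber. By cohomology and base change, the isomorphism lifts to a homomorphism over a neighborhood of the node. As $\rho$ is proper, the lift is an isomorphism over a smaller neighborhood. This proves (i), and hence (ii) in general.
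\end{proof}

Let $\fB$ be the smooth stack of triples $(C,\rho,\cV)$, where $C$ is a nodal curve of genus $g$ and $\cV$ is a standard bundle on the expansion $\rho$. Let $\fT$ be the stack of pairs $(C,F)$, where $F$ is a pure sheaf of rank $r$ on every component. Pushforward defines a morphism $\fB\to\fT$.

\begin{proposition}\label{prop:B}
There is a factorization $\fB\to\overline\fB\to\fT$ in which the first map is a good moduli space morphism of finite type with affine diagonal, and the second is projective with a relatively ample line bundle $H$. Over the locus of smooth curves, both maps are isomorphisms and $H$ is trivial.
\end{proposition}

\begin{proof}
We identify $\overline\fB$ locally with a normalized blow-up.

\emph{Step 1: a concave function.} We construct a function $\psi\colon\bR^r\to\bR$ with the following properties. It is invariant under $\Gamma$ and $-1$. It is affine with integer coefficients on each simplex of $\Sigma$. Its restriction to $[0,1]^r$ is concave, and the domains of linearity of this restriction are exactly the maximal simplices in the cube.

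Put $\theta(z)=\{z\}(1-\{z\})$, where $\{z\}$ is the fractional part. The symmetry of $\Xi$ gives $\sum_{\xi\in\Xi}\xi^2=\kappa\sum_j\varepsilon_j^2$ for some integer $\kappa$. Therefore
\[
\psi_0=\kappa\sum_j\theta\circ\varepsilon_j-\sum_{\xi\in\Xi}\theta\circ\xi
\]
is affine on each cell. It is invariant under $\Gamma$ and $-1$, and it bends strictly concavely across each wall in the interior of the cube. Now raise its value at each vertex of level $i$ by a rational number $\delta_i$, where $0=\delta_0<\delta_1\ll\dots\ll\delta_r\ll1$, and interpolate on $\Sigma$. This is the usual concave function for a sequence of stellar subdivisions. A positive multiple is the required $\psi$.

At a node of $\cC$, the action of the stabilizer on $\cV$ determines the corresponding vertex $\lambda_i$ up to $\Gamma$ and $-1$. We may therefore define $H$ to be the invertible fractional ideal on $\fB$ locally generated by $\prod u_i^{e_i\psi(\lambda_i)}$, the product being over all nodes of $\cC$.

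\emph{Step 2: families over a valuation ring.} Consider a point of $\fT$ over a discrete valuation ring with valuation $v$, whose generic curve is smooth. \'Etale locally at a node $xy=t$ of the special fiber, the sheaf is a reflexive module on a singularity of type $A$. So it has the form $\bigoplus_j(x,t_j)$ with $t_j\mid t$. The class of $(x,t_j)$ in the local class group $\bZ/v(t)$ is $v(t_j)$. By Krull--Schmidt, once the branches are ordered, the vector
\[
\mu=\big(v(t_1),\dots,v(t_r)\big)/v(t)
\]
is well defined modulo $\Gamma$. If the sheaf is the pushforward of a standard bundle with word $\lambda$, then Lemmas \ref{lem:push} and \ref{lem:standard} give, modulo $\Gamma$,
\begin{equation}\label{eq:mu}
\mu=\sum_i\frac{e_iv(u_i)}{v(t)}\,\lambda_i.
\end{equation}
This is a convex combination with positive coefficients. In particular, the nodes of $\cC$ over the given node contribute $v(t)\psi(\mu)$ to $v(H)$.

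\emph{Step 3: the blow-up.} We use Faltings' local model of $\fT$ \cite[\S3]{Faltings}. It says that $\fT$ is covered by smooth charts $S\to\fT$ of the following form. On an \'etale neighborhood of each node, the curve is $xy=t$ and the sheaf is $M(A,A')$ for $r\times r$ matrices $A,A'$. The resulting map from $S$ to the product, over the nodes, of the schemes $\{AA'=A'A=t\}$ is smooth. After localizing $S$ in the \'etale topology, we may assume that each neighborhood maps isomorphically onto its image along the singular locus.

We write the argument for one node. For several nodes, take the product of the ideals and of the toric charts below. Let $S^\circ=\{t\neq0\}$; all blow-ups are performed on the reduced closure of $S^\circ$.

Let $I_j$ be the ideal of $j\times j$ minors of $A$. Where all the $I_j$ are invertible, Gaussian elimination gives locally, up to permuting rows and columns,
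\[
A=L\diag(A_1,\dots,A_r)L',\qquad A_j=s_0\cdots s_{j-1},\qquad t=s_0\cdots s_r.
\]
Here $L$ and $L'$ are lower and upper unitriangular, and $s_r$ is regular because $A'=tA^{-1}$ is. Conversely, arbitrary $L,L',s_0,\dots,s_r$ define a triple $(A,A',t)$ with all $I_j$ principal. So the blow-up of $I_1\cdots I_{r-1}$ is covered by open sets that are smooth over $\Spec k[s_0,\dots,s_r]$. In terms of the torus coordinates $t,A_1,\dots,A_r$, this affine space is the toric variety of the cone over
\[
\Delta=\{0\le\mu_1\le\dots\le\mu_r\le1\}.
\]

The set $\Delta$ is a union of simplices of $\Sigma$. On a maximal simplex $\sigma\subset\Delta$, write $\psi$ as
\[
\ell_\sigma(\mu)=c_{\sigma,0}+\sum_{j=1}^rc_{\sigma,j}(\mu_1+\dots+\mu_j).
\]
We claim that $c_{\sigma,j}>0$ for $1\le j<r$. Take $\mu$ in the interior of $\sigma$, and let $\mu'$ be obtained by interchanging $\mu_j$ and $\mu_{j+1}$. Then $\ell_\sigma(\mu')>\psi(\mu')=\ell_\sigma(\mu)$, and the difference is $c_{\sigma,j}(\mu_{j+1}-\mu_j)$. This proves the claim. As $I_r$ is principal, we obtain a fractional ideal
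\[
J=\sum_{\sigma\subset\Delta}t^{c_{\sigma,0}}I_1^{c_{\sigma,1}}\cdots I_r^{c_{\sigma,r}},
\]
which has $I_1\cdots I_{r-1}$ as a factor.

Let $\overline S\to S$ be the normalized blow-up of $J$. It dominates the previous blow-up, on which $J$ is monomial with order function $\psi$. Hence $\overline S$ is covered by open sets $U$, each smooth over the affine toric variety $U_\sigma$ of the cone over some $\sigma\subset\Delta$. On $U$ the matrix $A$ is equivalent to $\diag(A_1,\dots,A_r)$.

Take a discrete valuation ring mapping to $\fB_S=\fB\times_\fT S$ with generic point over $S^\circ$. If $v(t)=0$, then $v(J)=v(H)=0$. Otherwise, the Smith normal form of $A$ gives a representative $\mu\in\Delta$ of the invariant of Step 2, with $v(I_j)=v(t)(\mu_1+\dots+\mu_j)$. Thus
\[
v(J)=v(t)\min_\sigma\ell_\sigma(\mu)=v(t)\psi(\mu)=v(H).
\]
Since $\fB_S$ is smooth and $S^\circ$ is dense in it, we conclude that $J\cO_{\fB_S}=H$. We obtain a morphism $\fB_S\to\overline S$, and $H$ is the pullback of a line bundle that is ample over $S$.

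\emph{Step 4: the preimage $\fB_U$ of a chart $U$.} Let $b_0,\dots,b_r$ be the vertices of $\sigma$ and put $e_i=e(b_i)$. Define $\bA^{2r+2}\to U_\sigma$, with coordinates $u_i^\pm$ on the source, by
\begin{equation}\label{eq:cox}
t=\prod_i(u_i^+u_i^-)^{e_i},\qquad A_j=\prod_i(u_i^+u_i^-)^{e_i\varepsilon_j(b_i)}.
\end{equation}
This is surjective on dense tori; let $D$ be the kernel. The $D$-invariant monomials are exactly the regular monomials on $U_\sigma$. So, with $\widetilde U=U\times_{U_\sigma}\bA^{2r+2}$, the map $[\widetilde U/D]\to U$ is a good moduli space. We claim that $\fB_U\cong[\widetilde U/D]$.

Through any point of $\fB_U$ choose a valuation ring as in Step 3. If $v(t)>0$, its vector $\mu$ lies in $\sigma$. By \eqref{eq:mu}, after acting by $\Gamma$, the vertices of the word at that point span the face of $\sigma$ containing $\mu$ in its relative interior. So the word is a subsequence of the full word \eqref{eq:word} of $\sigma$.

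The nodes in a chain are distinguished by their levels and labels. Hence the boundary of $\fB_U$ is a sum of Cartier divisors $E_i^\pm$, one for each letter $b_i^\pm$. At a generic point of $E_i^\pm$ we have $v(t)=e_i$ and $\mu=b_i$. Therefore
\[
\Div(t)=\sum_ie_i(E_i^++E_i^-),\qquad \Div(A_j)=\sum_ie_i\varepsilon_j(b_i)(E_i^++E_i^-).
\]
The choices of equations $u_i^\pm$ for the $E_i^\pm$ satisfying \eqref{eq:cox} thus form a $D$-torsor $P\to\fB_U$, with an equivariant map $P\to\widetilde U$.

We construct an inverse. Over $\widetilde U$, the model of the full word pushes forward to $\bigoplus_jM(A_j,t/A_j)\cong M(A,A')$. We glue this model, along the complement of the node, to the smooth locus of the curve with its given sheaf. The result is a standard bundle whose boundary divisors have equations $u_i^\pm$, that is, a map $\widetilde U\to P$. The composite $\widetilde U\to P\to\widetilde U$ is the identity, since it is so on a dense open set.

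For the other composite, let $T\to P$ be smooth with $T$ a scheme. We have two standard bundles $(\cC,\cV)$ and $(\cC',\cV')$ over $T$ with the same pushforward and the same divisors $E_i^\pm$. They are identified over the smooth locus of $C_T\to T$. It suffices to show that this identification extends uniquely.

\'Etale locally, both are pulled back from the model of the full word, with some $u_i^\pm$ possibly invertible. The two systems of functions $u_i^\pm$ agree up to units. So do the two systems $x,y$, because their divisors on the normal space $C_T$ are the parts of $\Div(t)$ on the two branches. The model is toric, so $(\cC,\cV)$ and $(\cC',\cV')$ are isomorphic \'etale locally on $C_T$. The local isomorphisms $\cC\cong\cC'$ are unique, as these stacks are normal, separated and birational to $C_T$. Hence they glue. By Lemma \ref{lem:standard}(ii), the sheaves $\rho_*\mathcal Hom(\cV,\cV')$ and $\rho_*\mathcal Hom(\cV',\cV)$ are Cohen--Macaulay. The singular locus of $C_T\to T$ has codimension at least two. So the given identification of $\cV$ with $\cV'$ and its inverse extend uniquely. This proves the claim.

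We have shown that $\fB_S\to\overline S$ is a good moduli space. Good moduli spaces are unique and commute with base change, so the schemes $\overline S$ descend to $\overline\fB\to\fT$. The pushforward of $H$ is a relatively ample line bundle on $\overline\fB$, which we again call $H$.
\end{proof}

\section{Semistability and invariant theory}\label{sec:git}

We now take up the situation of Theorem \ref{thm:split}. We may assume that $B$ is connected. Let $g$ be the genus of the curves, and fix a relatively very ample $\cO(1)$ on $C$, of degree $d$ on the fibers. Once $\Xi$, $\psi$ and a few integers have been fixed, all our constructions commute with \'etale base change on $B$. We may therefore check their properties assuming that $B$ is a scheme.

The $\SL_r$-frame bundle $X$ of $\cE$ is representable and cohomologically affine over $C$, hence affine over $C$. The same holds for the $\GL_r$-frame bundle. Locally on $C$, the latter embeds equivariantly as a closed subscheme of $W\times C$ for a representation $W$ of $\GL_r$. By quasi-compactness one $W$ suffices. We choose $\Xi$ to contain the nonzero weights of $W$.

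Let $\fS$ be the stack of twisted splittings for which $s^*\cE$ is standard. It is open in the stack of all twisted splittings by Lemma \ref{lem:standard}. The morphism $s\mapsto s^*\cE$, from $\fS$ to the pullback of $\fB$ to $B$, is affine and of finite type. Indeed, it is the Weil restriction of such a morphism along the flat proper family $\cC$.

For $s\in\fS$ we write $F=\rho_*s^*\cE$. As $\det\cE$ is trivial, Riemann--Roch gives
\[
\chi(F(m))=r(dm+1-g).
\]

\subsection{Compatible filtrations}

Put $\cT_a=\pi_*\big((\cE^\vee)^{\otimes a}\big)$, a coherent sheaf on $C$. A local section $\tau$ of $\cT_a$ induces a map $\tau_s\colon F^{\otimes a}\to\rho_*\cO_\cC=\cO_C$. For a vector space $V$ of dimension at least $r$, consider the graded $\cO_C$-algebra
\[
\cA(V)=\pi_*\Sym(V\otimes\cE^\vee).
\]
Its piece of degree $a$ is a quotient of $V^{\otimes a}\otimes\cT_a$.

Choose $a_0$ such that $\cA(k^r)$ is generated in degrees at most $a_0$. By Cauchy's formula only partitions with at most $r$ rows occur in $\cA(V)$, so $\cA(k^r)$ generates $\cA(V)$ as a $\GL(V)$-module. Hence every $\cA(V)$ is generated in degrees at most $a_0$. This is Weyl's polarization argument. Choose $\gamma\ge0$ such that $\cT_a(a\gamma)$ is relatively globally generated for $1\le a\le a_0$. From now on $a$ ranges over these values.

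Let $s$ be a geometric point of $\fS$. A filtration of $F$ will mean a finite decreasing filtration whose nonzero graded pieces are pure of dimension one. This is the same as a filtration of $F_\eta$ for each generic point $\eta$. We call $F^\bullet$ \emph{compatible} if
\begin{enumerate}[(a)]
\item $\sum_ii\dim\gr^iF_\eta=0$ for every $\eta$, and
\item every $\tau_s$ vanishes on $F^{i_1}\otimes\dots\otimes F^{i_a}$ whenever $i_1+\dots+i_a>0$.
\end{enumerate}
These are exactly the filtrations induced by degenerations at the generic points. To see this, note that $X$ is the closed locus $\det=1$ in the total space of $\Hom(k^r,\cE)$. So $\cO_X$ is a quotient of $\cA(k^r)$. Lift $s(\eta)$ to $x\in X(\kappa(\eta))$, and let $\nu$ be a cocharacter of $\SL_r$. Then $\lim_{t\to0}\nu(t)x$ exists if and only if (b) holds for the filtration in which $F^i_\eta$ is the sum of the weight spaces of weight at least $i$.

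We call $s$ \emph{semistable} if
\[
w(F^\bullet)\coloneqq\sum_ii\,\chi(\gr^iF)\le0
\]
for all compatible filtrations. By (a), this agrees with Definition \ref{def:ss} on smooth curves, and $w(F^\bullet)$ is unchanged by twisting with $\cO(m)$.

\begin{lemma}\label{lem:bounded}
The sheaves $F$ of the semistable points of $\fS$ form a bounded family.
\end{lemma}

\begin{proof}
All bounds below depend only on $r,g,d,a_0,\gamma$. Let $F_\alpha$ be the pullback of $F$, modulo torsion, to a component of the normalization of the curve. Then $F\subset\bigoplus F_\alpha$ has bounded colength. The trivialization of $\det\cE$ gives $\det F_\alpha\hookrightarrow\cO$, so $\deg F_\alpha\le0$. As $\chi(F)$ is fixed, each $\deg F_\alpha$ is bounded.

Fix $\alpha$. Let $\mu=(\mu_1\ge\dots\ge\mu_r)$ be the Harder--Narasimhan slopes of $F_\alpha$, and choose a basis $f_1,\dots,f_r$ of its generic fiber splitting that filtration. Suppose that $\tau_s(f_{j_1},\dots,f_{j_a})\ne0$ for some $\tau$. We may take $\tau$ to be a global section of $\cT_a(a\gamma)$. Tensor products of semistable bundles are semistable, so $\mu_{j_1}+\dots+\mu_{j_a}\le a\gamma d$.

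Consider the cone of $\omega\in\bR^r$ defined by the following conditions: $\sum\omega_j=0$; $\omega_i\ge\omega_j$ whenever $\mu_i\ge\mu_j$; and $\omega_{j_1}+\dots+\omega_{j_a}\le0$ for each tuple as above. Only finitely many such systems occur, and $\mu$ violates each condition by a bounded amount. The distance to a polyhedral cone is at most a constant times the largest violation of its defining conditions \cite{Hoffman}. So there is a rational $\omega$ in the cone with $|\omega-\mu|$ bounded.

Give $f_j$ the weight $\omega_j$, and use the trivial filtration on the other components. After clearing denominators this is a compatible filtration. Before clearing them, its weight is $\langle\omega,\mu\rangle+O(|\omega|)$, where the error comes from the colength of $F$. Semistability gives $|\mu|^2\le O(|\mu|+1)$. Thus $\mu$ is bounded, and so are the $F_\alpha$ and $F$.
\end{proof}

\subsection{A cone of invariants}

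We encode a splitting by invariants, as in Schmitt's singular principal bundles \cite{SchmittS}. For a large integer $m$, let $V$ be a vector space of dimension $r(dm+1-g)$. Let $\cZ\to\cX$ be the total space of $\Hom(V,\cE(m))$. Its good moduli space over $C$ is
\[
Z=\Spec_C\bigoplus_{j\ge0}\cA(V)_j(-jm).
\]
Let $\bS\to B$ be the scheme of sections of $Z\to C$. It is affine and of finite type over $B$, and it carries an action of $\GL(V)$. The scalars contract $\bS$ onto the zero section $B$. Hence
\[
M=\Proj_B\cO_\bS^{\SL(V)}
\]
is projective over $B$. Let $\bS^\sst$ be the open locus where some $\SL(V)$-invariant of positive degree is nonzero. Then $\bS^\sst\to M$ is a good quotient by $\GL(V)$.

A splitting $s\in\fS$ and a linear map $q\colon V\to H^0(F(m))$ define a morphism $\cC\to\cZ\to Z$. It factors through $C$, since $\rho_*\cO=\cO$. We obtain a point $z(s,q)\in\bS$, and this construction works in families.

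For a filtration $V^\bullet$, put $w(V^\bullet)=\sum i\dim\gr^iV$. Call $V^\bullet$ \emph{adapted} to $(s,q)$ if every $\tau_s$ vanishes on $qV^{i_1}\otimes\dots\otimes qV^{i_a}$ whenever $i_1+\dots+i_a>0$. If $\lambda$ is a cocharacter splitting $V^\bullet$, this says exactly that $\lim_{t\to0}z(s,q\lambda(t)^{-1})$ exists. The Hilbert--Mumford criterion for affine schemes \cite[Proposition 2.5]{King} therefore reads
\begin{equation}\label{eq:HM}
z(s,q)\in\bS^\sst\iff w(V^\bullet)\le0\ \text{ for every adapted filtration } V^\bullet.
\end{equation}
If $F^\bullet$ is compatible, then $q^{-1}H^0(F^\bullet(m))$ is adapted. There is a converse.

\begin{lemma}\label{lem:kempf}
If $V^\bullet$ is adapted, then there are a compatible filtration $F^\bullet$ and an integer $e>0$ with $qV^i\subset H^0(F^{ei}(m))$ for all $i$.
\end{lemma}

\begin{proof}
It suffices to treat each generic point $\eta$ and then take a common multiple of the integers $e$. Work over $L=\kappa(\eta)$, and lift $s(\eta)$ to $x\in X(L)$. Let $\SL_r\times\bG_m$ act on the affine scheme $X_L\times\Hom(V,L^r)\times\bA^1$ by
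\[
(h,t)\cdot(x',q',u)=(hx',\,hq'\lambda(t)^{-1},\,tu).
\]
The orbit closure of $(x,q,1)$ is closed and $\SL_r$-invariant, so it has closed image in $Z_L\times\bA^1$. As $V^\bullet$ is adapted, this image meets $\{u=0\}$. Hence so does the orbit closure.

Kempf's theorem \cite[\S4]{Kempf} says that, over a perfect field, if the orbit closure of a rational point meets a closed invariant subscheme, then some rational cocharacter has its limit in that subscheme. We obtain a cocharacter $(\nu,e)$ over $L$ with limit in $\{u=0\}$. Then $e>0$. Convergence of $\nu(t)x$ says that the filtration defined by $\nu$ is compatible. Convergence of $\nu(t)q\lambda(t)^{-e}$ gives the inclusions.
\end{proof}

\begin{proposition}\label{prop:git}
For all sufficiently large $m$, the following hold at every geometric point $s$ of $\fS$.
\begin{enumerate}[(i)]
\item Let $q\colon V\to H^0(F(m))$ be any linear map with $z(s,q)\in\bS^\sst$. Then $H^1(F(m-1))=0$, the map $q$ is an isomorphism, and $s$ is semistable.
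\item If $s$ is semistable, then $H^1(F(m-1))=0$, and $z(s,q)\in\bS^\sst$ for every isomorphism $q$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a finite map $p$ from the curve to $\bP^1$ with $p^*\cO(1)=\cO(1)$. Write $p_*F=\bigoplus_{j=1}^{rd}\cO(n_j)$ with $n_1\ge\dots\ge n_{rd}$.

(i) The map $q$ is injective. Otherwise, giving weight $1$ to $\ker q$ and weight $0$ to the quotient would contradict \eqref{eq:HM}. The partial sums of the $\cO(n_j)$ induce a flag on $V\subset H^0(F(m))$. Let $v_j$ be the dimension of its $j$-th graded piece. Then $\sum v_j=\dim V$, and
\begin{equation}\label{eq:vj}
v_j\le n_j+m+1\quad\text{whenever } v_j>0.
\end{equation}

A global section of $\cT_a(a\gamma)$ gives a map $(p_*F)^{\otimes a}\to(p_*\cO_C)(a\gamma)$. The bundle $p_*\cO_C$ has no summand of positive degree, because the curve is reduced. So this map kills every summand of degree greater than $a\gamma$. It follows that giving weight $n_j-\gamma$ to the $j$-th piece defines an adapted filtration of $V$. By \eqref{eq:HM} and \eqref{eq:vj},
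\[
0\ge\sum_jv_j(n_j-\gamma)\ge\sum_jv_j^2-(m+1+\gamma)\dim V.
\]
The average of the $v_j$ is $\bar v=m+(1-g)/d$. Hence
\[
\sum_j(v_j-\bar v)^2\le rd\,\bar v\Big(\gamma+1+\frac{g-1}d\Big).
\]
If some $v_j$ were zero, the left side would be at least $\bar v^2$. This is impossible once $m$ exceeds a bound depending only on $r,d,g,\gamma$. So all $v_j$ are positive, and \eqref{eq:vj} gives $n_j+m\ge0$ for all $j$. Thus $H^1(F(m-1))=0$ and $h^0(F(m))=\dim V$, so $q$ is an isomorphism.

Finally, let $F^\bullet$ be compatible. Since $\chi(F^i(m))\le h^0(F^i(m))$, with equality when $F^i=F$, summation by parts gives
\[
w(F^\bullet)\le w\big(H^0(F^\bullet(m))\big)\le0.
\]

(ii) By Lemma \ref{lem:bounded}, the $n_j$ are bounded. This gives the vanishing for large $m$. Choose an integer $c\ge0$ with $rd(n_1+1)\le c$ for all semistable $s$. Let $F'\subset F$ be a subsheaf and write $p_*F'=\bigoplus_{i=1}^{r'}\cO(n'_i)$. Then $n_i'\le n_1$, so $\chi(F')\le c$ and
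\begin{equation}\label{eq:h0}
h^0(F'(m))-r'm=\sum_i\max(n_i'+1,-m)\le\max\big(\chi(F'),\,c-m\big).
\end{equation}

By Lemma \ref{lem:kempf} and \eqref{eq:HM}, it suffices to prove $w(H^0(F^\bullet(m)))\le0$ for every compatible filtration. Such a filtration consists of a chain $0=F_0\subsetneq F_1\subsetneq\dots\subsetneq F_l=F$, with $l\le rd$, and weights $\omega_1\ge\dots\ge\omega_l$. For a fixed chain, conditions (a) and (b) define a rational polyhedral cone $\Omega$ of weights. The cone depends only on the ranks of the $F_j$ on the components and on which products $F_{j_1}\otimes\dots\otimes F_{j_a}$ are killed by all $\tau_s$. So only finitely many cones occur, independently of $s$ and $m$.

For each cone let
\[
\Lambda_\Omega=\Big\{y\in\bZ_{\le c}^{\,l-1}\ \Big|\ \sum_{j<l}(\omega_j-\omega_{j+1})y_j+\omega_l\,r(1-g)\le0\ \text{ for all }\omega\in\Omega\Big\}.
\]
This set is stable under decreasing the coordinates. By Dickson's lemma, each of its elements lies below one of finitely many maximal elements. So there is a constant $c'$ such that every $\Lambda_\Omega$ is stable under $(y_j)\mapsto(\max(y_j,-c'))$.

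Take $m\ge c+c'$, and let $r_j$ be the rank of $p_*F_j$. Semistability says that $(\chi(F_j))_j\in\Lambda_\Omega$. By \eqref{eq:h0}, the vector $(h^0(F_j(m))-r_jm)_j$ also lies in $\Lambda_\Omega$. The terms involving $r_jm$ cancel by (a), and the resulting inequality is $w(H^0(F^\bullet(m)))\le0$.
\end{proof}

\section{Proof of Theorem \ref{thm:split}}

Fix $m$ as in Proposition \ref{prop:git}. Let $\Quot^\circ\to B$ parametrize the quotients $V\otimes\cO(-m)\to F$ such that $F$ is pure of rank $r$ on each component, $H^1(F(m-1))=0$, and $V\to H^0(F(m))$ is an isomorphism. It is open in a relative Quot scheme.

Let $Q'$ be the stack of pairs $(s,q)$ with $s\in\fS$ and $(F,q)\in\Quot^\circ$. It is affine and of finite type over $\fB\times_\fT\Quot^\circ$. By Proposition \ref{prop:B}, it has a good moduli space $\overline Q{}'$ over $B$, which is affine and of finite type over $\overline\fB\times_\fT\Quot^\circ$. In particular, $\overline Q{}'$ is separated and of finite type over $B$.

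The map $z\colon Q'\to\bS$ factors through $\overline Q{}'$. Let $Q\subset Q'$ and $\overline Q\subset\overline Q{}'$ be the preimages of $\bS^\sst$. Everything is $\GL(V)$-equivariant, and $H$ pulls back to a linearized line bundle on $\overline Q$. By Proposition \ref{prop:git}, the open substack $[Q/\GL(V)]\subset\fS$ is exactly the semistable locus.

\begin{proposition}\label{prop:proper}
The morphism $\overline Q\to\bS^\sst$ is proper, and $H$ is relatively ample.
\end{proposition}

\begin{proof}
The morphism is separated and of finite type, so we check the existence part of the valuative criterion. Let $R$ be a discrete valuation ring with fraction field $L$ and uniformizer $\varpi$. Let $z_R\in\bS^\sst(R)$, and suppose its generic point lifts to $\overline Q$. After a finite extension it lifts to a point $(s_L,q_L)$ of $Q$.

We first extend over the generic points $\zeta$ of the special fiber of $C_R$. The local ring $\cO_{C_R,\zeta}$ is a discrete valuation ring with uniformizer $\varpi$. It maps to $Z$ by $z_R$, and $(s_L,q_L)$ lifts its generic point to $\cZ$. By \cite[Theorem 1.1]{BIS}, for the good moduli space of a finite type stack with affine diagonal, such a generic lift extends to a root stack of the valuation ring. So, after adjoining a root of $\varpi$ to $R$, the pair $(s_L,q_L)$ extends over every $\Spec\cO_{C_R,\zeta}$. In particular, we obtain a lattice in $F_L$ at each $\zeta$.

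Choose a coherent extension of $F_L$ to $C_R$ with these stalks, and let $F$ be its double dual. The scheme $C_R$ is Gorenstein of dimension two. Therefore $F$ is Cohen--Macaulay, and taking the double dual changes neither the generic fiber nor the stalks at the $\zeta$. So $F$ is an $R$-point of $\fT$. Good moduli space morphisms satisfy the existence part of the valuative criterion \cite[Theorem A.8]{AHLH}. By Proposition \ref{prop:B}, after a further extension of $R$, the bundle $s_L^*\cE$ extends to a standard bundle $\cV$ on an expansion $\rho\colon\cC\to C_R$ with $\rho_*\cV=F$.

Locally on $C_R$, the splitting $s_L$ is a section of $\rho_*W(\cV)$ over the generic fiber, and it is regular at each $\zeta$. By Lemma \ref{lem:standard}(ii), this sheaf is $R$-flat with pure special fiber. If $\varpi^js_L$ is regular and $j>0$, then its reduction vanishes at every $\zeta$ and hence is zero. So $\varpi^{j-1}s_L$ is regular. By induction $s_L$ extends to a section of $W(\cV)$. The extension satisfies the equations of the frame bundle of $\cE$, because $\cC$ is $R$-flat. The local extensions are unique, so they glue to $s\in\fS(R)$.

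The same argument extends $q_L$ to $q\colon V\to H^0(F(m))$. We have $z(s,q)=z_R$, since $\bS$ is separated over $B$. Proposition \ref{prop:git}(i), applied to the special fiber, now shows that $(s,q)\in Q(R)$. This proves properness.

The point $z(s,q)$ determines the map $\bigwedge^rV\to H^0(\cO(rm))$ given by the trivialization of $\det\cE$. This map determines the kernel of $V\otimes\cO(-m)\to F$ at the generic points, and hence everywhere, as $F$ is pure. So a reduced geometric fiber of $\overline Q\to\bS^\sst$ maps to a single point of $\Quot^\circ$. It is proper, and it is quasi-affine over the corresponding fiber of $\overline\fB\to\fT$. It is therefore finite over that fiber. Thus $H$ is ample on every fiber of $\overline Q\to\bS^\sst$, and so it is relatively ample.
\end{proof}

The last step is a relative quotient, as in the construction of the Hilbert compactification in \cite{SchmittH}.

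\begin{proof}[Proof of Theorem \ref{thm:split}]
The invariant morphism $\phi\colon\overline Q\to\bS^\sst\to M$ is a projective morphism followed by an affine one, and $H$ is ample for it. Let $\overline Q{}^\sst$ be the $H$-semistable locus relative to $M$. It has the good quotient
\[
K=\Proj_M\bigoplus_{j\ge0}\big(\phi_*H^{\otimes j}\big)^{\GL(V)}.
\]
This algebra is finitely generated. Its degree zero part is finite over $\cO_M$, because $\overline Q\to\bS^\sst$ is proper and $\bS^\sst\to M$ is a good quotient. So $K$ is projective over $M$, and hence over $B$.

Let $Q^\sst\subset Q$ be the preimage of $\overline Q{}^\sst$, and put $\cK=[Q^\sst/\GL(V)]$. This is an open substack of $\fS$ of finite type over $B$. Both maps in
\[
\cK\longrightarrow[\overline Q{}^\sst/\GL(V)]\longrightarrow K
\]
are good moduli space morphisms, which proves (i).

Over the open part of $B$ where the curve is smooth, $H$ is equivariantly trivial. There $\phi$ is affine and the invariant section $1$ vanishes nowhere, so $\overline Q{}^\sst=\overline Q$. Thus $\cK$ agrees there with the semistable locus of $\fS$, which proves (ii).
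\end{proof}

\section{Stable maps to Artin stacks: proof of Theorem \ref{thm:maps}}

\begin{proof}[Proof of Theorem \ref{thm:maps}]
Let $B=\overline{\cM}_{g,n}(Y,\delta)$. It is a proper Deligne--Mumford stack with projective coarse space \cite{FP}. Let $f\colon C\to Y$ be the universal map, with markings $p_i$. The line bundle $\omega_{C/B}(\sum p_i)\otimes f^*\cO_Y(3)$ is relatively ample. The base change $\cX\times_YC\to C$ is a good moduli space morphism, and $\cE$ pulls back to a faithful $\SL_r$-bundle. Theorem \ref{thm:split} gives $\cK\to K\to B$.

A twisted splitting defines a map $s\colon\cC\to\cX$ from an oriented twisted pointed curve. From $s$ one recovers $(C,f)$ and $\rho$ by stabilizing the map induced by $\pi s$ on the coarse curve. Stabilization is defined in families and commutes with base change \cite{BM}. The condition that it be an expansion is open, by the local description in Section \ref{sec:chains}. So twisted splittings form an open substack of $\Mor_{g,n}(\cX,\delta)$, and we set $\cK_{g,n}(\cX,\delta)=\cK$.

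The Deligne--Mumford stack $K$ is projective over $B$. A power of a relatively ample line bundle descends to its coarse space $K_{g,n}(\cX,\delta)$, where it is ample over $\overline M_{g,n}(Y,\delta)$. So $K_{g,n}(\cX,\delta)$ is projective. In characteristic $0$ it is a good moduli space for $K$, and hence for $\cK$. This proves (i). If the source of $s$ is smooth, then $\pi s$ is stable by our assumption on $g,n,\delta$. So (ii) follows from Theorem \ref{thm:split}(ii).

For (iii), the properly stable locus of $\cX$ is the preimage of an open subset $Y^{\mathrm s}\subset Y$. The stable maps with smooth source whose image meets $Y^{\mathrm s}$ form an open subset of $\overline M_{g,n}(Y,\delta)$. Every splitting over such a map is semistable, so the maps in (iii) form the preimage of this subset in $\cK$. Their good moduli space is therefore open in $K_{g,n}(\cX,\delta)$. An automorphism of $s$ over the identity of the curve is determined at the generic point, so these maps have finite automorphism groups. Their good moduli space is thus a coarse moduli space.
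\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fano}]
The stack of K-semistable Fano varieties of given dimension and volume is a global quotient of finite type with affine diagonal. It has a projective good moduli space on which the CM line bundle is ample; see \cite{LXZ} and the references there. K-stable varieties are properly stable points. Apply Theorem \ref{thm:maps}, taking for $\cO_Y(1)$ a power of the CM line bundle and rescaling $\delta$ accordingly.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:affine}]
Here $Y=X/\!\!/G$ is affine, so the stack of stable maps to $Y$ is $B=\overline{\cM}_{g,n}\times Y$. Write $\omega_{\log}=\omega_{C/B}(\sum p_i)$. Choose integers $j$ and $l>0$ with $2j(2g-2+n)=l\epsilon$. On $\cX\times_YC$, take $\cE^{\oplus l}$ and replace one summand $\cL\oplus\cL^{-1}$ by
\[
\big(\cL\otimes\omega_{\log}^{\otimes j}\big)\oplus\big(\cL\otimes\omega_{\log}^{\otimes j}\big)^{-1}.
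\]
The result is a faithful bundle with trivialized determinant. With respect to it, a degeneration of a map from a smooth curve has weight
\[
lw+2j(2g-2+n)\wt(\cL)=l\big(w+\epsilon\wt(\cL)\big).
\]
Apply Theorem \ref{thm:split} to this bundle and conclude as in the proof of Theorem \ref{thm:maps}.
\end{proof}

\begin{thebibliography}{HLHIS26}

\bibitem[ACFW13]{ACFW} D.~Abramovich, C.~Cadman, B.~Fantechi, and J.~Wise, \emph{Expanded degenerations and pairs}, Comm. Algebra \textbf{41} (2013).

\bibitem[AHLH23]{AHLH} J.~Alper, D.~Halpern-Leistner, and J.~Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. \textbf{234} (2023).

\bibitem[Alp13]{Alper} J.~Alper, \emph{Good moduli spaces for Artin stacks}, Ann. Inst. Fourier \textbf{63} (2013).

\bibitem[AV02]{AV} D.~Abramovich and A.~Vistoli, \emph{Compactifying the space of stable maps}, J. Amer. Math. Soc. \textbf{15} (2002).

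\bibitem[BES24]{BES} D.~Bejleri, E.~Elmanto, and M.~Satriano, \emph{Proper splittings and projectivity for good moduli spaces}, arXiv preprint, 2024.

\bibitem[BIS25]{BIS} D.~Bejleri, G.~Inchiostro, and M.~Satriano, \emph{Root stack valuative criterion for good moduli spaces}, arXiv:2507.08642.

\bibitem[BM96]{BM} K.~Behrend and Yu.~Manin, \emph{Stacks of stable maps and Gromov--Witten invariants}, Duke Math. J. \textbf{85} (1996).

\bibitem[CKM14]{CKM} I.~Ciocan-Fontanine, B.~Kim, and D.~Maulik, \emph{Stable quasimaps to GIT quotients}, J. Geom. Phys. \textbf{75} (2014).

\bibitem[DLI24]{DLI} A.~Di Lorenzo and G.~Inchiostro, \emph{Stable maps to quotient stacks with a properly stable point}, arXiv:2411.16141.

\bibitem[EP16]{EP} E.~Esteves and M.~Pacini, \emph{Semistable modifications of families of curves and compactified Jacobians}, Ark. Mat. \textbf{54} (2016).

\bibitem[Fal96]{Faltings} G.~Faltings, \emph{Moduli-stacks for bundles on semistable curves}, Math. Ann. \textbf{304} (1996).

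\bibitem[FP97]{FP} W.~Fulton and R.~Pandharipande, \emph{Notes on stable maps and quantum cohomology}, Algebraic geometry, Santa Cruz 1995, Proc. Sympos. Pure Math. \textbf{62}, 1997.

\bibitem[FTT16]{FTT} E.~Frenkel, C.~Teleman, and A.~J.~Tolland, \emph{Gromov--Witten gauge theory}, Adv. Math. \textbf{288} (2016).

\bibitem[Gie84]{Gieseker} D.~Gieseker, \emph{A degeneration of the moduli space of stable bundles}, J. Differential Geom. \textbf{19} (1984).

\bibitem[HLH23]{HLH} D.~Halpern-Leistner and A.~Fernandez Herrero, \emph{The structure of the moduli of gauged maps from a smooth curve}, arXiv preprint, 2023.

\bibitem[HLHIS26]{HLHIS} D.~Halpern-Leistner, A.~Fernandez Herrero, G.~Inchiostro, and S.~Stephens, \emph{Alternative moduli of twisted curves}, arXiv:2610.30069.

\bibitem[Hof52]{Hoffman} A.~J.~Hoffman, \emph{On approximate solutions of systems of linear inequalities}, J. Research Nat. Bur. Standards \textbf{49} (1952).

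\bibitem[Kau05]{Kausz} I.~Kausz, \emph{A Gieseker type degeneration of moduli stacks of vector bundles on curves}, Trans. Amer. Math. Soc. \textbf{357} (2005).

\bibitem[Kem78]{Kempf} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. \textbf{108} (1978).

\bibitem[Kin94]{King} A.~D.~King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. \textbf{45} (1994).

\bibitem[LXZ22]{LXZ} Y.~Liu, C.~Xu, and Z.~Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. \textbf{196} (2022).

\bibitem[MT16]{MT} J.~Martens and M.~Thaddeus, \emph{Compactifications of reductive groups as moduli stacks of bundles}, Compos. Math. \textbf{152} (2016).

\bibitem[NS99]{NS} D.~S.~Nagaraj and C.~S.~Seshadri, \emph{Degenerations of the moduli spaces of vector bundles on curves II}, Proc. Indian Acad. Sci. Math. Sci. \textbf{109} (1999).

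\bibitem[Ols07]{Olsson} M.~Olsson, \emph{(Log) twisted curves}, Compos. Math. \textbf{143} (2007).

\bibitem[Sch02]{SchmittS} A.~Schmitt, \emph{Singular principal bundles over higher-dimensional manifolds and their moduli spaces}, Int. Math. Res. Not. (2002), no.~23.

\bibitem[Sch04]{SchmittH} A.~Schmitt, \emph{The Hilbert compactification of the universal moduli space of semistable vector bundles over smooth curves}, J. Differential Geom. \textbf{66} (2004).

\bibitem[Sol13]{Solis} P.~Solis, \emph{A complete degeneration of the moduli of $G$-bundles on a curve}, arXiv:1311.6847.

\end{thebibliography}

\end{document}
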